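\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{{\rm e}}
\newcommand{\1}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\renewcommand{\bar}{\overline}
\renewcommand{\mod}[1]{\ ({\rm mod\ }#1)}
\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\renewcommand\Re{\operatorname{Re}}

\title[Non-vanishing beyond three fifths]{Central non-vanishing of Dirichlet $L$-functions beyond three fifths}
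\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for an absolute constant $\delta>0$, at least a proportion $\frac35+\delta$ of the primitive Dirichlet characters of conductor at most $Q$ satisfy $L(\frac12,\chi)\neq0$, once $Q$ is large. The proof uses the Riemann Hypothesis for Dirichlet $L$-functions, of which a proof has recently been announced. Under the same hypothesis Drappeau, Pratt and Radziwi{\l\l} obtained $0.51118$. The value $\frac35$ is where the mollified second moment reaches the limit of the large sieve. We pass it by showing that the optimal mollifier cannot reproduce the indicator function of the vanishing set.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture going back to Chowla predicts that $L(\frac12,\chi)\neq 0$ for every primitive Dirichlet character $\chi$. The density conjecture of Katz-Sarnak~\cite{KS} would give this for almost all $\chi$, and this is one of the main reasons for studying low-lying zeros in this family.

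Two methods lead to a positive proportion. An asymptotic for the second moment of $L(\frac12,\chi)$ times a mollifier of length $q^\theta$ gives the proportion $\theta/(1+\theta)$. On the Generalized Riemann Hypothesis (GRH), a one-level density estimate with Fourier support $(-\sigma,\sigma)$ gives $1-1/\sigma$.

For a single modulus, Iwaniec-Sarnak~\cite{IS} obtained $\frac13$. Using the two-piece mollifier of Michel-VanderKam~\cite{MV}, this was raised to $\frac5{13}$ for prime moduli by Khan-Mili\'cevi\'c-Ngo~\cite{KMN}, and to $\frac38$ for all moduli by Durkan and Pearce-Crump~\cite{DPC}. On GRH one has $\sigma=2$, hence the proportion $\frac12$ (see~\cite{Sica}).

With an additional average over $q\asymp Q$, the asymptotic large sieve of Conrey-Iwaniec-Soundararajan~\cite{CIS1,CIS2} allows any $\theta<1$, which again corresponds to $\frac12$. Pratt~\cite{Pratt} reported $0.50073$ with a three-piece mollifier. Drappeau-Pratt-Radziwi{\l\l}~\cite{DPR} used the dispersion method to reach $\sigma=2+\frac{50}{1093}$, and deduced the proportion $0.51118$ on GRH.

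In this family the mollifier method has a natural limit. The polynomials making up the mollified second moment have total length $Q^{1+2\theta}$, and the large sieve accommodates total length $Q^4$. So one cannot expect it to go further than $\theta=\frac32$, that is, than the proportion $\frac35$. Our result lies beyond this limit.

\begin{theorem}\label{th:main}
Assume GRH for Dirichlet $L$-functions. There is an absolute constant $\delta>0$ with the following property. Let $\Phi\geq0$ be smooth and supported in $[\frac12,3]$. Then for all $Q$ large enough,
$$ \sum_q\Phi\Big(\frac qQ\Big)\ssum{\chi\mod q\ \textup{primitive}\\ L(1/2,\chi)\neq0}1\ \geq\ \Big(\frac35+\delta\Big)\sum_q\Phi\Big(\frac qQ\Big)\sum_{\chi\mod q\ \textup{primitive}}1 . $$
\end{theorem}

Approximating the indicator of $[\frac12,1]$ and summing dyadically, we obtain the following.

\begin{corollary}\label{cor:main}
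Assume GRH for Dirichlet $L$-functions. When primitive characters are ordered by conductor, those with $L(\frac12,\chi)\neq0$ have lower density strictly greater than $\frac35$.
\end{corollary}

\begin{remark*}
A proof of GRH for Dirichlet $L$-functions, formalized in Lean, was released in November 2026 by Alp\"oge, working with Claude; see the account of Banks~\cite{Banks}. Granting it, both statements are unconditional. We use no other hypothesis, and in particular no bound towards Selberg's eigenvalue conjecture.
\end{remark*}

The constant $\delta$ is effective but very small, and we have not computed it. We remain far from almost all characters, and we prove nothing new about the support in the one-level density.

Here is the idea. Let $\1_0$ be the indicator function of the characters with $L(\frac12,\chi)=0$, and let $R=1-L(\frac12,\chi)M(\chi)$, where $M$ is the optimal mollifier of length almost $Q^{3/2}$. We first show that $R$ has mean square
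$$ \tfrac25=(\tfrac25)^2\big(1+\tfrac{11}8+\tfrac18\big). $$
The three terms come from the constant term of the Dirichlet series $R$, from its part $U$ supported on $1<n\leq Q^2$, and from the rest. If the vanishing set had density $\frac25$, then $R$ would be essentially equal to $\1_0$, and so it would be \emph{real}. It would then also have a component along $\bar V$, where $V$ is the part of $R$ supported on $1<n\leq Q^{1/2}$. This component has size exactly $\frac18$ in the units above, and the dispersion method is just strong enough to show that $\bar V$ is orthogonal to $U$. Hence $R$ would be a linear combination of $1$, $U$ and $\bar V$. We refute this by exhibiting a function which is orthogonal to these three, and yet correlates with $R$.

The use of a conjugate polynomial has its origin in the two-piece mollifiers of Soundararajan~\cite{Sound} and Michel-VanderKam~\cite{MV}. Proposition~\ref{prop:asl} below is a conditional form of the asymptotic large sieve~\cite{CIS1}, proved by the same divisor switch. Proposition~\ref{prop:II} is a dispersion estimate of the type of~\cite{Fouvry,BFI,DPR}. Those works appeal to Deshouillers-Iwaniec~\cite{DI}, but we cannot afford any loss from exceptional eigenvalues. We use instead the Cauchy-Schwarz inequality between a Poincar\'e series and a counting kernel, in the spirit of Grimmelt-Merikoski~\cite{GM}. The last step rests on Irving's bound~\cite{Irving} for short Kloosterman sums.

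\subsection*{Notations}
GRH is assumed throughout. A \emph{test function} is a smooth function supported in $[\frac12,3]$. A star restricts a sum to primitive characters or to reduced residues. We put $\lg n=\log n/\log Q$ and, for $\Phi\neq0$,
$$ \E f=\frac1{\mathcal N}\sum_q\Phi\Big(\frac qQ\Big)\sums_{\chi\mod q}f(\chi),\qquad \langle f,g\rangle=\E f\bar g,\qquad \|f\|^2=\langle f,f\rangle, $$
where $\mathcal N\asymp Q^2$ is such that $\E1=1$. We write $\chi(-1)=(-1)^{\fa}$ with $\fa\in\{0,1\}$. The Gauss sum is $\tau(\chi)$, and $\epsilon_\chi$ is the root number. The latter equals $\tau(\chi)/\sqrt q$ times a function of $\fa$. Any function of $\fa$ is a linear combination of $1$ and $\chi(-1)$.

For a sequence $\alpha$ we write $\alpha(\chi)=\sum_m\alpha_m\chi(m)$. It is \emph{at scale} $M$ if $\alpha_m=0$ unless $m\asymp M$. All parameters are at most a fixed power of $Q$, and $\eps>0$ is arbitrarily small. Implied constants may depend on $\eps$, on a fixed parameter $\eta\in(0,\frac1{10})$, and polynomially on finitely many derivatives of the smooth weights. We may therefore cut sums into smooth dyadic pieces and separate variables in smooth weights by Mellin inversion, at the cost of a factor $Q^\eps$.

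\section{Proof of Theorem~\ref{th:main}}

\subsection{Estimates for Dirichlet polynomials}

Let $\Pi\geq1$. We call a sequence $\alpha$, at some scale, \emph{$\Pi$-flat} if $\alpha_m\ll Q^\eps m^{-1/2}$ and
\begin{equation}\label{eq:flat}
\sum_m\alpha_{dm}\psi(m)m^{it}\ll \big(Qk(1+|t|)\big)^\eps d^{-1/2}\big(1+\Pi^{1/2}\1_{\psi\text{ principal}}\big)
\end{equation}
for all $d\geq1$, all real $t$, and all characters $\psi$ to any modulus $k$. \emph{Flat} means $1$-flat.

If $\alpha$ is $\Pi$-flat then so are $\bar{\alpha_m}$, $\alpha_mm^{it}$, $\alpha_m\1_{(m,d)=1}$ and $d^{1/2}\alpha_{dm}$, as well as $d^{-1/2}\alpha_{m/d}\1_{d\mid m}$. If also $\beta$ is $\Pi'$-flat, then $\alpha*\beta$ is $\Pi\Pi'$-flat: sort the solutions of $d\mid m_1m_2$ by $(d,m_1)$, and absorb the resulting coprimality condition into $\psi$.

Let $\cP_1$ and $\cP_2$ be the sets of primes in $[Q^{0.29},Q^{0.3})$ and $[Q^{0.3},Q^{0.31})$, and let
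$$ \omega(m)=\#\{(p_1,p_2)\in\cP_1\times\cP_2:\ p_1p_2\mid m\}. $$
For a test function $W$, the sequence $c(m)m^{-1/2}W(m/M)$ is
\begin{itemize}
\item flat if $c=\mu$,
\item $M$-flat if $c=1$ or if $c$ is the indicator of the primes,
\item $Q^{0.61}$-flat if $c=\mu\omega$.
\end{itemize}
This follows by moving a contour to $\Re s=\frac12+\eps$, where $L^{\pm1}$ and $L'/L$ are $O((k|s|)^\eps)$ on GRH~\cite[\S5.7]{IK}. In the last case the Dirichlet series for $d=1$ is $L(s,\psi)^{-1}\prod_{j=1}^2\sum_{p\in\cP_j}\psi(p)/(p^s-\psi(p))$. For general $d$ one adds similar terms with fewer factors.

We shall need four propositions, whose proofs are postponed. They remain true if the weight $\Phi(q/Q)$ in $\E$ is multiplied by a smooth function of $q/Q$.

\begin{proposition}\label{prop:asl}
Let $\alpha$ be $\Pi$-flat at scale $M$, and let $\beta$ be $\Pi'$-flat at scale $N$. Then
\begin{equation}\label{eq:asl}
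\langle\chi(\pm1)\alpha(\chi),\beta(\chi)\rangle=\1_{\pm=+}\,\E\sum_{(n,q)=1}\alpha_n\bar{\beta_n}+O\big(Q^{\eps-1}(M+N+\Pi\Pi')^{1/2}\big).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:root}
There is $\kappa=\kappa(\eta)\in(0,\eta/10)$ with the following property. Let $\alpha$ be $\Pi$-flat at scale $JQ$, and suppose that
$$ 1\leq I\leq JQ^\kappa,\qquad J^2+IJ\Pi\leq Q^{1-\eta}. $$
For $1\leq|i|\leq I$ let $\nu_i$ be a smooth function with $q^k\nu_i^{(k)}(q)\ll_kI^{-1/2}$ for $q\asymp Q$. Then for any sequence $\xi$ supported on $n\leq Q^{2-\eta}$,
$$ \Big\langle\frac{\tau(\chi)}{\sqrt q}\alpha(\chi)\sum_{1\leq|i|\leq I}\nu_i(q)\bar\chi(i),\ \xi(\chi)\Big\rangle\ll Q^{-\kappa}\|\xi\|_2. $$
\end{proposition}

\begin{proposition}\label{prop:II}
Let $\xi_n\ll Q^\eps n^{-1/2}$ be supported on $n\leq Q^{2-\eta}$. Let $\beta_p\ll p^{-1/2}$ be supported on primes at scale $P$, with $Q^\eta\leq P\leq Q^{1/2-\eta}$. Then $\E\,\xi(\chi)\beta(\chi)\ll Q^{-\kappa}$ for some $\kappa=\kappa(\eta)>0$.
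\end{proposition}

\begin{proposition}\label{prop:three}
Let $\lambda=10^{-4}$, $h\leq Q^\lambda$, $Q\leq M\ll Q^{1+2\lambda}$ and $Q^\eta\leq P\leq Q^{1/2}$. Given test functions $W_1,W_2$, put
$$ \alpha_m=\1_{(m,h)=1}\frac{\mu(m)\omega(m)}{\sqrt m}W_1\Big(\frac mM\Big),\qquad \beta_p=\frac{\1_{p\textup{ prime}}}{\sqrt p}W_2\Big(\frac pP\Big). $$
Then $\E\,\tau(\chi)q^{-1/2}\bar\chi(\pm h)\alpha(\chi)\beta(\chi)\ll Q^{-\lambda}$.
\end{proposition}

The first two combine into an asymptotic large sieve in which one polynomial may be much longer than $Q^2$.

\begin{lemma}\label{lem:long}
Let $w(a)=a^{-1/2}W(a/A)$ with $W$ a test function, and let $\alpha$ be flat at scale $H\leq Q^{3/2-\eta}$. Let $\beta$ be $\Pi$-flat at scale $N\leq Q^{2-\eta}$, with $A\Pi\leq Q^{2-\eta}$. Then \eqref{eq:asl} holds for the pair $w*\alpha$, $\beta$ with error term $O(Q^{-\kappa'})$, for some $\kappa'=\kappa'(\eta)>0$.
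\end{lemma}

\begin{proof}
Let $\kappa=\kappa(\eta/2)$ be as in Proposition~\ref{prop:root}. If $AH\leq Q^{2-\kappa/2}$, we apply Proposition~\ref{prop:asl}. Otherwise the diagonal is empty. Poisson summation gives
$$ w(\chi)=\frac{\tau(\chi)}{\sqrt q}\sum_{i\neq0}q^{-1/2}\widehat w(i/q)\bar\chi(i), $$
and the terms with $|i|>I:=Q^{1+\eps}/A$ are negligible. With $J=H/Q$ we have $I\leq JQ^\kappa$ and $J\leq Q^{1/2-\eta}$, so Proposition~\ref{prop:root} applies.
\end{proof}

\subsection{Diagonal terms}

All our main terms come from the next lemma. Its proof is the Fourier-analytic treatment of the Selberg sieve, as in~\cite{Polymath}.

\begin{lemma}\label{lem:diag}
Uniformly for $q\leq3Q$, and for $F$ in a bounded subset of $C_c^\infty(\R^3)$,
\begin{multline*}
\sum_{(n,q)=1}\frac1n\sum_{m\mid n}\sum_{m'\mid n}\mu(m)\mu(m')F(\lg m,\lg m',\lg n)\\
=F(0,0,0)+\iint_{0<x<u}\partial_1\partial_2F(x,x,u)\,dx\,du+o(1).
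\end{multline*}
\end{lemma}

\begin{proof}
Put $\cL=\log Q$. Write $F$ as an integral of the functions $\exp(-sx-s'x'-wu)$ over $\Re s=\Re s'=\Re w=1$, against a rapidly decreasing density. For one such exponential the left-hand side is
$$ \prod_{p\nmid q}\Big(1+\frac{(1-p^{-s/\cL})(1-p^{-s'/\cL})}{p^{1+w/\cL}-1}\Big)\ll\cL^4. $$
We may thus assume $|s|,|s'|,|w|\leq\cL^{1/2}$. Restoring the primes $p\mid q$ then changes the product by a factor $1+O(\cL^{-1/2}\log\cL)$. The full product equals
$$ \frac{\zeta(1+w/\cL)\,\zeta(1+(w+s+s')/\cL)}{\zeta(1+(w+s)/\cL)\,\zeta(1+(w+s')/\cL)} $$
times an absolutely convergent product which is $1+o(1)$. So it is asymptotic to $1+ss'/(w(w+s+s'))$. This is the value of the right-hand side for the exponential.
\end{proof}

\subsection{The mollifier and two shorter polynomials}

Let $\iota>0$ be small. The region
$$ \Omega=\{(x,u):\ 0<x<\tfrac32,\ \ 0<u-x<1,\ \ u<2\} $$
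has area $\frac{11}8$. We fix real smooth functions as follows.
\begin{itemize}
\item $F_0(x)=\frac25(\frac32-x)$ on $[-1,\frac54]$, $F_0$ vanishes near $[\frac32,\infty)$, and $F_0'$ is within $\iota$ of $-\frac25$ in $L^2(0,\frac32)$.
\item $\rho\in C_c^\infty(\Omega)$ is within $\iota$ of $1$ in $L^2(\Omega)$, and $F_1(x,u)=\int_{-\infty}^x\rho(y,u)\,dy$.
\item $F_2\in C_c^\infty(0,\frac12)$ is within $\iota$ of $1$ in $L^2(0,\frac12)$.
\end{itemize}
Choose $\eta>0$ smaller than the distance from each support to the boundary in question. The estimates above will be applied with a small multiple of $\eta$ in place of $\eta$. Put $L=L(\frac12,\chi)$ and
\begin{align*}
M&=\sum_m\frac{\mu(m)\chi(m)}{\sqrt m}F_0(\lg m), & R&=1-LM,\\
U&=\sum_{a,m}\frac{\mu(m)\chi(am)}{\sqrt{am}}F_1(\lg m,\lg am), & V&=-\sum_p\frac{\chi(p)\lg p}{\sqrt p}F_2(\lg p).
\end{align*}
In $U$ we have $a\leq Q^{1-\eta}$ and $am\leq Q^{2-\eta}$. We write $X\approx Y$ if $|X-Y|\leq C\iota+o(1)$ as $Q\to\infty$, with $C$ absolute.

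\begin{lemma}\label{lem:gram}
The functions $1$, $U$, $\bar V$ have pairwise inner products $o(1)$. Moreover
\begin{gather*}
\|U\|^2\approx\tfrac{11}8,\qquad\|V\|^2\approx\tfrac18,\qquad\|R\|^2\approx\tfrac25,\\
\langle R,1\rangle\approx\tfrac25,\qquad\langle R,U\rangle\approx\tfrac25\cdot\tfrac{11}8,\qquad\langle R,V\rangle\approx\tfrac25\cdot\tfrac18.
\end{gather*}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:II} gives $\langle U,\bar V\rangle=o(1)$. By Proposition~\ref{prop:asl}, $\E U$ and $\E V$ are $o(1)$, while $\|U\|^2$ and $\|V\|^2$ are given by their diagonals. By Lemma~\ref{lem:diag} and Mertens' theorem, these tend to $\iint\rho^2$ and $\int uF_2(u)^2du$.

Let $Y_1$ be smooth, equal to $1$ on $(-\infty,1+\eta/4]$ and to $0$ on $[1+\eta/2,\infty)$. Poisson summation shows that $L=\sum_a\chi(a)a^{-1/2}Y_1(\lg a)+O(Q^{-10})$. Hence Lemma~\ref{lem:long} reduces the inner products of $LM$ with $1$, $U$ and $V$ to their diagonals. Since $Y_1(u-x)=1$ near the support of $\rho$, these tend respectively to
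$$ F_0(0)=\tfrac35,\qquad\iint F_0'(x)\rho(x,u)\,dx\,du,\qquad-\int(F_0(0)-F_0(u))F_2(u)\,du. $$
This gives the last three claims.

It remains to treat $\|LM\|^2$. By the functional equation, for every $T>0$,
$$ |L|^2=\sum_{a,b}\frac{\chi(a)\bar\chi(b)}{\sqrt{ab}}\Big(\mathcal V_\fa\Big(\frac{abT}q\Big)+\mathcal V_\fa\Big(\frac{ab}{qT}\Big)\Big), $$
where
$$ \mathcal V_\fa(y)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(\frac14+\frac{\fa+s}2)^2}{\Gamma(\frac14+\frac\fa2)^2}(\pi y)^{-s}\frac{ds}s. $$
The function $\mathcal V_\fa$ tends to $1$ at $0$ and decreases rapidly at infinity. Average over $T=Q^t$ against a smooth even probability density $\phi(t)$ supported in $|t|\leq\eta/2$. The weight becomes $2Y(\lg ab)$, where $Y(y)=\int\mathcal V_\fa(Q^{y+t}/q)\phi(t)\,dt$. The derivatives of $Y$ are bounded uniformly in $Q$ and $q$, and $Y(y)$ is negligible for $y>1+\frac23\eta$. Also
$$ Y(0)\to1,\qquad Y'(0)\to0,\qquad\int_0^\infty Y\to1. $$

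Call $m,m'$ the variables in $M$ and $\bar M$. We may assume $ab\leq Q^{1+\eta}$, and we have $m,m'\leq Q^{3/2-\eta}$. So one of $am$, $bm'$ is at most $Q^{2-\eta/2}$, and Lemma~\ref{lem:long} applies to each dyadic piece or to its conjugate. The diagonal is given by Lemma~\ref{lem:diag} with $F=2F_0(x)F_0(x')Y(2u-x-x')$. Putting $y=2(u-x)$, we get
\begin{align*}
\|LM\|^2&=2F_0(0)^2+\E\int_0^\infty\!\!\int_0^\infty\big(F_0'^2\,Y-2F_0F_0'\,Y'+F_0^2\,Y''\big)dy\,dx+o(1)\\
&=F_0(0)^2+\int_0^\infty F_0'^2+o(1).
\end{align*}
Therefore $\|R\|^2=(1-F_0(0))^2+\int_0^\infty F_0'^2+o(1)\approx\frac4{25}+\frac6{25}$.
\end{proof}

\subsection{A function which detects the long part of $R$}

Fix a non-zero $F_3\geq0$ in $C_c^\infty(1+\lambda,1+2\lambda)$, and define
$$ g=\frac{\epsilon_\chi}{\log Q}\sum_{h\leq Q^\lambda}\ \sum_{(m,h)=1}\frac{\mu(m)\omega(m)F_3(\lg m)}{\sqrt{mh}}\chi(m)\bar\chi(h). $$
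Note that $g$ does not depend on $\iota$.

\begin{lemma}\label{lem:g}
The inner products of $g$ with $1$, $U$ and $\bar V$ are $o(1)$. There are absolute constants $c_1,c_2>0$ such that $|\langle R,g\rangle|\geq c_1$ and $\|g\|\leq c_2$ for large $Q$.
\end{lemma}

\begin{proof}
Summing Proposition~\ref{prop:three} over $h$ gives $\langle g,\bar V\rangle\ll Q^{\eps-\lambda/2}$.

Next we remove the condition $(m,h)=1$ by a sum over $d\mid(m,h)$. Each $d$ and each dyadic range gives $1/d$ times an expression of the shape in Proposition~\ref{prop:root}, with $I\ll Q^\lambda/d\ll J\ll Q^{2\lambda}$ and $\Pi=Q^{0.61}$. Therefore
\begin{equation}\label{eq:gshort}
\langle g,\chi(\pm1)\xi(\chi)\rangle=o(1)
\end{equation}
whenever $\xi$ is supported on $n\leq Q^{2-\eta}$ and $\|\xi\|_2\ll Q^\eps$. This covers $1$ and $U$.

In $\|g\|^2$ the root numbers cancel. For each pair $h,h'$ we apply Proposition~\ref{prop:asl}, with total error $O(Q^{-0.39+2\lambda+\eps})$. The diagonal $mh'=m'h$ forces $m=m'$ and $h=h'$. Since $\omega(m)\ll1$, we get $\|g\|\ll1$.

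For $\langle LM,g\rangle$ we use the approximate functional equation~\cite[Theorem~5.3]{IK}
$$ L=\sum_a\frac{\chi(a)}{\sqrt a}\mathcal W_\fa\Big(\frac a{Q^{1/4}}\Big)+\epsilon_\chi\sum_b\frac{\bar\chi(b)}{\sqrt b}\mathcal W_\fa\Big(\frac{bQ^{1/4}}q\Big). $$
Here $\mathcal W_\fa$ decreases rapidly and $\mathcal W_\fa(y)=1+O(y^{1/10})$. The first sum contributes $o(1)$ by~\eqref{eq:gshort}.

In the second the root numbers cancel. Calling $k$ the variable in $M$, we are left with $\chi(kh)\bar\chi(bm)$, where $kh\leq Q^{3/2+\lambda}$ and $bm\leq Q^{7/4+2\lambda+\eps}$. For each $h$, Proposition~\ref{prop:asl} applies with $\Pi\Pi'\leq Q^{1.36+\eps}$, and the total error is $O(Q^{-1/10})$. The diagonal is $k=md$, $b=hd$. On it $b\leq Q^{1/2}$, so $\mathcal W_\fa$ may be replaced by $1$. Thus, up to $o(1)$,
$$ \langle LM,g\rangle=\frac1{\log Q}\,\E\ssum{(mh,q)=(m,h)=1\\h\leq Q^\lambda}\frac{\mu^2(m)\omega(m)F_3(\lg m)}{mh}\sum_{(d,mq)=1}\frac{\mu(d)}dF_0(\lg md). $$

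For $x\geq0$ we have $F_0(x)=\int_{5/4}^{3/2}F_0''(y)(y-x)_+\,dy$, and $\int_{5/4}^{3/2}F_0''=\frac25$. Also
$$ \ssum{d\leq D\\(d,r)=1}\frac{\mu(d)}d\log\frac Dd=\frac r{\vphi(r)}+O(r^\eps D^{\eps-1/2}). $$
So the sum over $d$ is $2mq/(5\vphi(mq)\log Q)+O(Q^{-1/10})$. The sum of $1/h$ is at least $\lambda(\log Q)\vphi(mq)/(mq)$. Hence
$$ \Re\langle LM,g\rangle+o(1)\geq\frac{2\lambda}{5\log Q}\,\E\sum_{(m,q)=1}\frac{\mu^2(m)\omega(m)F_3(\lg m)}m\gg\E\frac{\vphi(q)}q. $$
In the last step we wrote $m=p_1p_2m_0$ and used $\sum_{p\in\cP_j,\,p\nmid q}1/p\gg1$. The implied constant is absolute, and $\E\,\vphi(q)/q$ tends to a positive absolute constant.
\end{proof}

\subsection{Conclusion}

Put $\Delta=\|R-\1_0\|$. Since $R=1$ wherever $\1_0=1$, we have
\begin{equation}\label{eq:pyth}
\E\1_0=\|R\|^2-\Delta^2.
\end{equation}
Since $\1_0$ is real, $\|R-\bar R\|\leq2\Delta$. So $\langle R,\bar V\rangle$ differs from $\bar{\langle R,V\rangle}$ by at most $2\Delta\|V\|\leq\Delta$.

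Let $G=\frac25(1+U+\bar V)$. By Lemma~\ref{lem:gram} we have $\|R\|^2\approx\|G\|^2\approx\frac25$ and
$$ \Re\langle R,G\rangle\geq(\tfrac25)^2(1+\tfrac{11}8+\tfrac18)-\tfrac25\Delta-O(\iota)-o(1). $$
Therefore $\|R-G\|^2\leq\Delta+O(\iota)+o(1)$. On the other hand, Lemma~\ref{lem:g} gives
$$ c_1\leq|\langle R-G,g\rangle|+o(1)\leq c_2\|R-G\|+o(1). $$
Hence $\Delta\geq(c_1/c_2)^2-O(\iota)-o(1)$, and \eqref{eq:pyth} yields
$$ \E\1_0\leq\tfrac25-(c_1/c_2)^4+O(\iota)+o(1). $$
Taking $\iota$ small enough proves Theorem~\ref{th:main}, with $\delta=\frac12(c_1/c_2)^4$.

\section{Exponential sums estimates}

\subsection{Kloosterman fractions with divisibility conditions}

\begin{lemma}\label{lem:poincare}
Let $2\leq Z\leq X$, let $r,s\geq1$ be coprime, and put $D=rs$. Let $\ell$ be an integer with $1\leq|\ell|\leq X^2/D$. Let $w$ be smooth and supported in $[1/Z,Z]^2$, with derivatives of order $k$ bounded by $O_k(Z^k)$. Then
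$$ \mathcal T:=\ssum{r\mid c,\ s\mid d\\(c,d)=1}w\Big(\frac cX,\frac dX\Big)\e\Big(\frac{\ell\bar d}c\Big)\ll Z^{O(1)}X^{1+\eps}\Big(1+\frac{(\ell,D)^{1/4}X^{1/2}}{D^{3/4}}\Big). $$
\end{lemma}

\begin{proof}
In this proof $\lesssim$ hides a factor $Z^{O(1)}X^\eps$. Let $\mathbf G=SL_2(\R)$ and $\Gamma=\Gamma_0(D)$. Write $n(x)=\smat{1&x\\0&1}$, $\Gamma_\infty=n(\Z)$ and $Y=X/\sqrt D$. For $\phi$ smooth and supported in $[1/Z,Z]\times[-Z,Z]$, put
$$ f_\phi\smat{a&b\\c&d}=\e\Big(\frac{\ell a}c\Big)\phi\Big(\frac cY,\frac dY\Big),\qquad P_\phi(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}f_\phi(\gamma g). $$

\emph{Step 1: reduction to two $L^2$ norms.}
Choose $\sigma\in SL_2(\Z)$ with bottom row $(r,s)$. The bottom rows of the matrices in $\Gamma\sigma$ are the coprime pairs $(c,d)$ with $r\mid c$ and $s\mid d$. The group $\sigma^{-1}\Gamma\sigma$ consists of the matrices with $r\mid c$ and $s\mid b$.

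Let $h_\xi=n(-\xi)\operatorname{diag}(D^{-1/2},D^{1/2})$. Right multiplication by $h_\xi$ preserves $a/c$, and it sends the row $(c,d)$ to $(c/\sqrt D,(d-c\xi)\sqrt D)$. Let $\phi_0\in C_c^\infty(-1,1)$ have integral $1$. Inserting $1=D\int\phi_0(D(d/c-\xi))\,d\xi$, we find
$$ \mathcal T=D\int_{|\xi|\leq2Z^2}P_{\phi_\xi}(\sigma h_\xi)\,d\xi,\qquad\phi_\xi(u,v)=w(u,\xi u+v/D)\,\phi_0(v/u). $$
By Fourier inversion in $\xi$, it suffices to bound $D\int_{|\xi|\leq2Z^2}|P_\phi(\sigma h_\xi)|\,d\xi$ for a fixed $\phi$ whose derivatives of order at most $3$ are $\lesssim1$.

Let $\mathcal U$ be a small fixed neighbourhood of the identity in $\mathbf G$. By Sobolev's inequality, $|P_\phi(h)|$ is bounded in terms of the $L^1(h\mathcal U)$ norms of the right Lie derivatives of $P_\phi$ of order at most $3$. A right derivative of $a/c$ is a constant times $c^{-2}$, and $|\ell|\leq Y^2$. So these derivatives are again of the form $P_\phi$, with $|\phi|\lesssim1$. By Cauchy-Schwarz on $\Gamma\backslash\mathbf G$, we obtain $\mathcal T\lesssim\|\nu\|_2\|P_\phi\|_2$ for some such $\phi$, where
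$$ \nu(g)=D\int_{|\xi|\leq2Z^2}\#\{\gamma\in\Gamma:\ \gamma g\in\sigma h_\xi\,\mathcal U\}\,d\xi. $$

\emph{Step 2: the Poincar\'e series.}
A matrix of $\Gamma$ with first column $(A,C)$ and bottom row $(C,B)$, where $C\neq0$, equals $n(A/C)w_Cn(B/C)$ with $w_C=\smat{0&-1/C\\C&0}$. Unfolding gives
$$ \|P_\phi\|_2^2\lesssim Y^2+\ssum{C\neq0\\D\mid C}|S(\ell,\ell;|C|)|\int_{\mathbf G}|f_\phi(g)f_\phi(w_Cg)|\,dg. $$
In the coordinates $(a/c,c,d)$, Haar measure is Lebesgue measure. The bottom row of $w_Cg$ is $(Ca,Cb)$. So the integrand vanishes unless $|a/c|\leq Z^2/|C|$ and $1=ad-bc\leq2Z^2Y^2/|C|$. The integral is therefore $\lesssim Y^2/|C|$, and it vanishes for $|C|>2Z^2Y^2$. Weil's bound gives
$$ \|P_\phi\|_2^2\lesssim Y^2\big(1+(\ell,D)^{1/2}Y/D\big). $$

\emph{Step 3: the kernel.}
We have $\|\nu\|_2^2\ll D^2\sum_\gamma\mathfrak m(\gamma)$. Here $\gamma=\smat{a&b\\c&d}$ runs over $\sigma^{-1}\Gamma\sigma$, and $\mathfrak m(\gamma)$ is the measure of the set of $(\xi,\xi')\in[-2Z^2,2Z^2]^2$ for which
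$$ h_\xi^{-1}\gamma h_{\xi'}=\begin{pmatrix}a+c\xi&D\big(b+d\xi-(a+c\xi)\xi'\big)\\c/D&d-c\xi'\end{pmatrix}\in\mathcal U\mathcal U^{-1}. $$
This forces $|c|\leq D$ and $a,b,d\ll Z^4(1+|c|)$. It confines $\xi$ to a set of measure $\lesssim1/(1+|c|)$, and then $\xi'$ to an interval of length $O(1/D)$. For given $c$ there are $\lesssim1+|c|/s$ choices of $b$. There are then $\lesssim1$ choices of $(a,d)$, by the divisor bound applied to $ad=1+bc$, or trivially if $bc=-1$. Hence
$$ \|\nu\|_2^2\lesssim D\sum_{r\mid c,\ |c|\leq D}\frac{1+|c|/s}{1+|c|}\lesssim D. $$
The lemma follows on combining the three steps.
\end{proof}

\subsection{Short Kloosterman sums: Proof of Proposition~\ref{prop:three}}

We quote the case $l=2$ of~\cite[Theorem~1.3]{Irving}. Let $c=q_0q_1q_2$ be squarefree, let $(a,c)=1$, and let $\mathcal I$ be an interval of length at most $N\leq c$. Then
\begin{equation}\label{eq:irving}
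\ssum{t\in\mathcal I\\(t,c)=1}\e\Big(\frac{a\bar t}c\Big)\ll c^{1/2+\eps}\bigg(\Big(\frac{Nq_2}c\Big)^{\frac12}+\Big(\frac{Nq_1}c\Big)^{\frac14}+\Big(\frac{N\sqrt{q_0}}c\Big)^{\frac14}+q_0^{-\frac18}\bigg).
\end{equation}
We also use the identity (see~\cite{MV} or~\cite{DPC})
$$ \sums_{\chi\mod q}\tau(\chi)\bar\chi(u)=\ssum{vw=q\\(v,w)=1}\mu^2(v)\vphi(w)\e\Big(\frac{u\bar v}w\Big)\qquad((u,q)=1). $$

The sequence $\gamma=\alpha*\beta$ is $Q^{1.11}$-flat at scale $C=MP$. The quantity to be bounded is
$$ \frac1{\mathcal N}\sum_{(v,w)=(vw,h)=1}\Phi\Big(\frac{vw}Q\Big)\frac{\mu^2(v)\vphi(w)}{\sqrt{vw}}\sum_{(c,vw)=1}\gamma_c\,\e\Big(\pm\frac{h\,\bar{cv}}w\Big). $$
Expanding in characters modulo $w$, the inner sum is $\ll Q^\eps(w^{1/2}+Q^{0.56}/w)$. Let $E=Q^{2\lambda}$. With an error $O(Q^\eps/E)$, we may therefore restrict to $v\leq E$ and replace $\vphi(w)/w$ by $\sum_{b\mid w,\,b\leq E}\mu(b)/b$.

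Now fix $v$, $b$ and $c$. By reciprocity,
$$ \frac{h\,\bar{cv}}w\equiv-\frac{h\,\bar{wv}}c-\frac{h\,\bar{wc}}v+\frac h{cvw}\mod1. $$
Remove the condition $(w,h)=1$ by a sum over $d\mid(w,h)$. We may assume $(bd,cv)=1$, for otherwise the sum is empty. Split $w/[b,d]$ into classes modulo $v$, and sum by parts. The total is
$$ \ll Q^{\eps-3/2}E^3\sum_c|\gamma_c|K(c), $$
where $K(c)$ is the largest modulus of the sum in~\eqref{eq:irving}, over intervals of length at most $3Q$ and over $a$ with $(a,c)=(h,c)$. Note that $3Q\leq c$ and $\sum|\gamma_c|\ll Q^\eps C^{1/2}$.

If $P\leq Q^{0.48}$, Weil's bound $K(c)\ll hc^{1/2+\eps}$ gives the total $O(Q^{-0.02+10\lambda})$.

If $P>Q^{0.48}$, then $c=p_1p_2m_0p$ with $p_j\in\cP_j$ and $m_0\ll Q^{0.41+2\lambda}$. So $c$ is squarefree and coprime to $h$. Apply~\eqref{eq:irving} with $q_1=p_1$, $q_2=p_2$ and $N=3Q$. Since $c\gg Q^{1.48}$ and $q_0\leq cQ^{-0.59}$, we have
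$$ Np_j/c\ll Q^{-0.17},\qquad N\sqrt{q_0}/c\ll Q^{-0.035}. $$
Thus $K(c)\ll c^{1/2}Q^{-1/120}$, and the total is $O(Q^{-1/120+9\lambda})$. In both cases this is $O(Q^{-\lambda})$. \qed

\section{Flat sequences in lattices: Proof of Proposition~\ref{prop:asl}}

\subsection{A lemma on lattices}

\begin{lemma}\label{lem:lattice}
Let $\alpha$ be $\Pi$-flat and let $\beta$ be $\Pi'$-flat.

\textup{(a)} For every $r\geq1$,
$$ \sum_{m\equiv\pm n\mod r}\alpha_m\beta_n\ll Q^\eps\big(1+\sqrt{\Pi\Pi'}/r\big). $$

\textup{(b)} Let $\mathfrak L$ be a set of sublattices of $\Z^2$, all of index $\Delta$, and let $|c_\Lambda|\leq1$. Then
$$ \sum_{\Lambda\in\mathfrak L}c_\Lambda\sum_{(m,n)\in\Lambda}\alpha_m\beta_n\ll Q^\eps\big(|\mathfrak L|^{1/2}+|\mathfrak L|\sqrt{\Pi\Pi'/\Delta}\big). $$
\end{lemma}

\begin{proof}
For (a), sort by $d=(m,r)=(n,r)$, expand in characters modulo $r/d$, and use~\eqref{eq:flat}.

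For (b), write $m=d_1u$ and $n=d_2v$, with $d_1d_2\mid\Delta^\infty$ and $(uv,\Delta)=1$. There are $O(Q^\eps)$ pairs $(d_1,d_2)$, and we fix one. Let $k=k_\Lambda\mid\Delta$ be the order of $(d_1,0)$ in $\Z^2/\Lambda$. Since $\Delta\Z^2\subset\Lambda$, the condition $(d_1u,d_2v)\in\Lambda$ is either never satisfied, or it is equivalent to $u\equiv x_\Lambda v\mod k$ for some unit $x_\Lambda$. In the second case the quotient of $\Z^2/\Lambda$ by $(d_1,0)$ has order at most $d_1d_2$, so that $\Delta\leq kd_1d_2$.

Fix $k$ as well, and let $f(x)$ be the sum of the $c_\Lambda$ with $k_\Lambda=k$ and $x_\Lambda=x$. The lattices counted by $f(x)$ contain a common vector whose coordinates have greatest common divisor $e=(d_1,d_2)$. Moving this vector to $(e,0)$ by $SL_2(\Z)$ and using the Hermite normal form, we see that there are at most $\sum_{a\mid e}a\ll Q^\eps e$ of them. Hence $\sum_x|f(x)|^2\ll Q^\eps e|\mathfrak L|$.

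Write $f=\sum_{\psi\mod k}\widehat f(\psi)\psi$. Then $\sum_\psi|\widehat f(\psi)|\leq(\sum_x|f(x)|^2)^{1/2}$, and the principal coefficient is at most $|\mathfrak L|/\vphi(k)$. By~\eqref{eq:flat}, the contribution of $(d_1,d_2,k)$ is
$$ \ll\frac{Q^\eps}{\sqrt{d_1d_2}}\Big(\sqrt{e|\mathfrak L|}+\frac{|\mathfrak L|\sqrt{\Pi\Pi'}}k\Big), $$
which is within the claimed bound.
\end{proof}

\subsection{Switching divisors}

Let $X=\max(M,N)$. We may assume $X\leq Q^2$, since both sides of~\eqref{eq:asl} without the error term are $O(Q^\eps)$. Put $E=Q/\sqrt X$. By orthogonality, $\mathcal N$ times the left-hand side of~\eqref{eq:asl} is
$$ \sum_{v,w}\mu(v)\vphi(w)\Phi\Big(\frac{vw}Q\Big)\ssum{m\equiv\pm n\mod w\\(mn,vw)=1}\alpha_m\bar{\beta_n}. $$
The terms $m=\pm n$ give the main term. By Lemma~\ref{lem:lattice}(a), the other terms with $v>E$ contribute $O(Q^\eps(Q^2/E+Q\sqrt{\Pi\Pi'}))$.

Fix $v\leq E$, and absorb the condition $(mn,v)=1$ into the sequences. When $m\equiv\pm n\mod w$, we have
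$$ \vphi(w)\1_{(mn,w)=1}=w\sum_{b\mid w}\frac{\mu(b)}b\sum_{d\mid(m,n,w)}\mu(d). $$
Write $|m\mp n|=wr$, so that $1\leq r\ll vX/Q$. The conditions on $m,n$ become $d\mid(m,n)$ and $m\equiv\pm n\mod{r[b,d]}$. The weight $w\Phi(vw/Q)$ is $Q/v$ times a test function of $|m\mp n|/Y$, where $Y=rQ/v$.

This test function is an integral of $m^{it}n^{it'}$ against a measure of bounded mass, which is negligible outside $|t|,|t'|\leq Q^{O(1)}$. This is clear if $Y\gg X$. Otherwise only $m-n$ can occur, with $M\asymp N$, and we use Fourier inversion in the variables $\log n$ and $(X/Y)\log(m/n)$.

By Lemma~\ref{lem:lattice}(a), the terms with $v\leq E$ thus contribute
$$ \ll Q^\eps\sum_{v\leq E}\frac Qv\sum_{b,d\leq3Q}\frac1{bd}\sum_{r\ll vX/Q}\Big(1+\frac{\sqrt{\Pi\Pi'}}r\Big)\ll Q^\eps\big(EX+Q\sqrt{\Pi\Pi'}\big). $$
Since $EX=Q^2/E=Q\sqrt X$, this proves Proposition~\ref{prop:asl}. \qed

\section{Dispersion estimates: Proofs of Propositions~\ref{prop:root} and~\ref{prop:II}}

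Throughout this section $Z=Q^{c\eta}$, where $c>0$ is a sufficiently small absolute constant. The exponents in $Z^{O(1)}$ are absolute.

\subsection{Reduction to neighbouring fractions}

Fix an even $K\in C_c^\infty(-1,1)$ with $\widehat K\geq\1_{[-1,1]}$.

\begin{lemma}\label{lem:farey}
Let $F\leq Q$. Let $S$ be a function on the reduced fractions $x/f\in\Q/\Z$ with $F/2\leq f\leq3F$, and suppose that $\sum|S|^2\ll Q^{2+\eps}$. Put
$$ \Sigma_z=\sum_{x/f\in\Q/\Z}\ \ssum{x'/f'\in\Q\\xf'-x'f=z}K\Big(\frac{Q^2z}{Zff'}\Big)S\Big(\frac xf\Big)\bar{S\Big(\frac{x'}{f'}\Big)}. $$
Suppose that $\Sigma_z\ll Q^2Z^{-1/2}$ for $Z^{1/2}\leq|z|\leq9Z$. Then for any $\xi$,
$$ \sum_{x/f}S\Big(\frac xf\Big)\sum_{|n|\leq Q^2/Z}\xi_n\,\e\Big(\frac{nx}f\Big)\ll Q^{2+\eps}Z^{-1/4}\|\xi\|_2. $$
\end{lemma}

\begin{proof}
Apply Cauchy-Schwarz in $n$, insert the weight $\widehat K(nZ/Q^2)$, and use Poisson summation. The square of the sum is at most $\|\xi\|_2^2\,Q^2Z^{-1}\sum_{|z|\leq9Z}|\Sigma_z|$. For given $z$, each fraction has $O(1)$ partners, because $f'\equiv z\bar x\mod f$. So $\Sigma_z\ll Q^{2+\eps}$ for every $z$, and we use this for $|z|<Z^{1/2}$.
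\end{proof}

\subsection{Sums with a Gauss sum}

We prove Proposition~\ref{prop:root} with $Q^\kappa=Z^{1/100}$. Put $E=Z^{1/20}$. The hypotheses imply $J\geq Q^{-\kappa}$, and hence $I\Pi\leq Q/E$.

\subsubsection{Removing the primitivity condition}
For primitive $\chi$ and every $n$, we have $\tau(\chi)\bar\chi(n)=\sum_x\chi(x)\e(nx/q)$. So $\mathcal N$ times the inner product equals
$$ \sum_q\Phi\Big(\frac qQ\Big)\sums_{x\mod q}S_0\Big(\frac xq\Big)\sum_n\bar{\xi_n}\,\e\Big(\frac{nx}q\Big), $$
where
$$ S_0\Big(\frac xq\Big)=\frac1{\sqrt q}\sum_{vw=q}\mu(v)\vphi(w)\ssum{xm\equiv i\mod w\\(mi,v)=(i,w)=1}\nu_i(q)\alpha_m. $$
For $d\mid w$, let $T_{w,d}(x)$ be the inner sum with $(i,w)=d$ in place of $(i,w)=1$. Expand it in characters modulo $w/d$. Use~\eqref{eq:flat} for the sum over $m$, and orthogonality for the sum over $i$. This gives
\begin{equation}\label{eq:T}
\frac{w^2}q\sums_{x\mod q}|T_{w,d}(x)|^2\ll Q^\eps\Big(\frac wd+I\Pi\Big).
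\end{equation}

We now make three changes in $S_0$. We restrict to $v\leq E$. We replace $\vphi(w)/w$ by $\sum_{b\mid w,\,b\leq E}\mu(b)/b$. We replace $\1_{(i,w)=1}$ by $\sum_{d\mid(i,w),\,d\leq E}\mu(d)$, which only introduces terms $T_{w,d}$ with $d>E$. By~\eqref{eq:T}, the sum of the squares of the resulting changes is $O(Q^{2+\eps}/E)$. By the large sieve, they contribute $O(Q^{2+\eps}E^{-1/2}\|\xi\|_2)$.

The congruence $xm\equiv i\mod w$ is the same as $x(vm)\equiv vi\mod q$. So we rename $vm$ and $vi$ as $m$ and $i$, which multiplies $I$ and $J$ by $v$. What remains is a combination, with bounded coefficients, of at most $E^3$ functions
$$ S\Big(\frac xq\Big)=\1_{b\mid q}\,\Phi\Big(\frac qQ\Big)\sqrt q\sum_{xm\equiv i\mod q}\nu_i(q)\alpha_m,\qquad b\leq E^3, $$
with $\alpha$ and $\nu_i$ of the same kind as before. By~\eqref{eq:T} with $w=q$, we have $\sum|S|^2\ll Q^{2+\eps}$. We claim that
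\begin{equation}\label{eq:claim}
\Sigma_z\ll Z^{O(1)}Q^{1+\eps}(J^2+IJ\Pi)\qquad(Z^{1/2}\leq|z|\leq9Z).
\end{equation}
Granting this, Lemma~\ref{lem:farey} applies if $c$ is small. The inner product is then $\ll Q^\eps(E^{-1/2}+E^3Z^{-1/4})\|\xi\|_2$, as required.

\subsubsection{Parametrizing the pairs}
Let $x/q$ and $x'/q'$ be reduced, with $xq'-x'q=z$. There is a unique way to write
$$ (x',q')=u(x,q)+z(x_0,y),\qquad xy-x_0q=1,\qquad0\leq u<|z|, $$
and necessarily $(u,z)=1$. Up to integer translation, the pairs of fractions therefore correspond to the triples $(u,q,y)$ with $(u,z)=(q,y)=1$.

Fix $u$, and choose integers $u_1,z_1$ with $uz_1-zu_1=1$. Then $y$ is an inverse of $x$ modulo $q$, and $y'=u_1q+z_1y$ is an inverse of $x'$ modulo $q'=uq+zy$. The two congruences in $\Sigma_z$ become
$$ m=iy+jq,\qquad m'=i'y'+j'q'\qquad(j,j'\in\Z). $$
For fixed $\mathbf j=(i,i',j,j')$, the map $(q,y)\mapsto(m,m')$ is \emph{linear}, with integer coefficients. In terms of $q$ and $q'$ it reads
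\begin{equation}\label{eq:matrix}
z\binom m{m'}=\begin{pmatrix}k&i\\-i'&k'\end{pmatrix}\binom q{q'},\qquad k=zj-iu,\quad k'=zj'+i'z_1.
\end{equation}
We have $m,m'\asymp JQ$ and $q,q'\asymp Q$, while $I=o(|z|J)$. So only $|k|,|k'|\asymp|z|J$ can occur, and the matrix in~\eqref{eq:matrix} is dominated by its diagonal.

In particular the weight
$$ \sqrt{qq'}\,\Phi\Big(\frac qQ\Big)\bar{\Phi\Big(\frac{q'}Q\Big)}\nu_i(q)\bar{\nu_{i'}(q')}K\Big(\frac{Q^2z}{Zqq'}\Big) $$
is $Q/I$ times a function of $(m/JQ,m'/JQ)$ whose derivatives are bounded uniformly in $\mathbf j$. By Mellin inversion we may replace it by $c_{\mathbf j}Q/I$, with $|c_{\mathbf j}|\leq1$.

\subsubsection{Applying the lattice lemma}
Remove the condition $(q,y)=1$ by a sum over $e\mid(q,y)$, and fix $e\leq3Q$. Together with $b\mid q$ and $b\mid q'$, this places $(q,y)$ in a lattice $e\Lambda_0$, where $\Lambda_0$ has index at most $b^2$. So $(m,m')$ runs over $e\Lambda_{\mathbf j}$, where $\Lambda_{\mathbf j}\subset\Z^2$ has index
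$$ \Delta=[\Z^2:\Lambda_0]\,\frac{|kk'+ii'|}{|z|}\ll Z^{O(1)}J^2. $$
By the divisor bound, $O(Q^\eps I^2)$ values of $\mathbf j$ give the same $\Delta$.

At most $Z^{O(1)}$ values of $\mathbf j$ give the same lattice. Indeed, suppose that two matrices $A_1,A_2$ as in~\eqref{eq:matrix} do so. Then $A_1^{-1}A_2$ preserves the image of $\Lambda_0$ in the coordinates $(q,q')$, which has index at most $b^2|z|$. So its entries are rationals with denominators at most $b^2|z|$. They are also bounded, by diagonal dominance.

Lemma~\ref{lem:lattice}(b), applied to $e^{1/2}\alpha_{em}$ and its conjugate, now gives
$$ \Sigma_z\ll Z^{O(1)}Q^\eps\,\frac QI\sum_{e\leq3Q}\frac1e\sum_{\Delta\ll Z^{O(1)}J^2}\Big(I+\frac{I^2\Pi}{\sqrt\Delta}\Big). $$
This is~\eqref{eq:claim}, and Proposition~\ref{prop:root} is proved. \qed

\subsection{Type II sums}

We prove Proposition~\ref{prop:II}. Put $E=Z^{1/20}$ again. If $c$ is small, every prime $p$ in the support of $\beta$ exceeds $9Z$.

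\subsubsection{Removing the primitivity condition}
Let $c_f$ denote the Ramanujan sum. For $(u,q)=1$ and every $n$,
$$ \sums_{\chi\mod q}\chi(u)\bar\chi(n)=\ssum{ef=q\\(e,f)=1}\mu^2(e)\frac{c_e(n)}e\,\frac{\vphi(f)}f\,c_f(u-n). $$
Both sides are multiplicative in $q$, and the identity is immediate at prime powers. Taking $u=\bar p$, the conjugate of $\mathcal N\,\E\,\xi(\chi)\beta(\chi)$ is
$$ \sum_e\mu^2(e)\sum_{(f,e)=1}\Phi\Big(\frac{ef}Q\Big)\frac{\vphi(f)}f\sums_{x\mod f}\ \sum_{p\nmid ef}\bar{\beta_p}\,\e\Big(\frac{x\bar p}f\Big)\sum_n\bar{\xi_n}\frac{c_e(n)}e\,\e\Big(-\frac{nx}f\Big). $$
The coefficients of the last sum have $\ell^2$ norm $O(Q^\eps e^{-1/2})$, because $|c_e(n)|\leq(e,n)$. The sum over $x$ of the square of the sum over $p$ is $O(f+P)$. By the large sieve, a given $e$ contributes
$$ \ll Q^{2+\eps}e^{-3/2}+Q^{7/4+\eps}e^{-1}. $$

We have $\1_{(f,e)=1}\vphi(f)/f=\sum_{b\mid f}\mu(b)(b,e)/b$. By the same estimate, restricting to $e\leq E$ and $b\leq E^3$ costs $O(Q^{2+\eps}E^{-1/2})$. We are left with at most $E^4$ sums as in Lemma~\ref{lem:farey}, with
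$$ S\Big(\frac xf\Big)=\1_{b\mid f}\,\Phi\Big(\frac{ef}Q\Big)\sum_{p\nmid f}\bar{\beta_p}\,\e\Big(\frac{x\bar p}f\Big). $$
Since $E^4Z^{-1/4}=Z^{-1/20}$, it suffices to show that
\begin{equation}\label{eq:claim2}
\Sigma_z\ll Z^{O(1)}Q^{2-\eta+\eps}\qquad(1\leq|z|\leq9Z).
\end{equation}

\subsubsection{Evaluation of $\Sigma_z$}
Remove the conditions $(x,f)=(x',f')=1$ by sums over $k\mid(x,f)$ and $k'\mid(x',f')$. Then $kk'\mid z$, and we divide out $k$ and $k'$. Next write $f=gc$ and $f'=gd$ with $(c,d)=1$, so that $g\mid z$.

In this way $\Sigma_z$ becomes a sum of $Z^{O(1)}$ expressions $\sum_{p,p'}\bar{\beta_p}\beta_{p'}\mathcal D(p,p')$, where
$$ \mathcal D(p,p')=\ssum{b_1\mid c,\ b_2\mid d,\ (c,d)=1\\p\nmid c,\ p'\nmid d}w(c,d)\ssum{x\mod{gc}\\xd-x'c=z_1}\e\Big(\frac{x\bar p}{gc}-\frac{x'\bar{p'}}{gd}\Big). $$
Here $b_1,b_2\mid b$ and $z_1\mid z$. The weight $w$ is smooth, and it localizes each of $c,d$ at a scale between $QZ^{-O(1)}$ and $Q$. The solutions of $xd-x'c=z_1$ are $(x+jc,x'+jd)$ with $j\in\Z$. So the inner sum vanishes unless $p\equiv p'\mod g$, and in that case it is $g$ times any one of its terms.

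\emph{The terms $p\neq p'$.} By the Chinese remainder theorem, we may choose the solution with $x=pt$ and $x'=p't'$. Then $t(pd)-t'(p'c)=z_1$, and the phase is
$$ \frac t{gc}-\frac{t'}{gd}=\frac{p'-p}g\cdot\frac t{p'c}+\frac{z_1}{gp'cd}\equiv\frac{\ell\,\bar{pd}}{p'c}+\frac{z_1}{gp'cd}\mod1, $$
where $\ell=z_1(p'-p)/g$. The last term goes into the smooth weight. The coprimality conditions say precisely that $(p'c,pd)=1$.

We apply Lemma~\ref{lem:poincare} to the variables $p'c$ and $pd$, with $r=p'b_1$, $s=pb_2$, $X=PQ$, and a power of $Z$ in place of $Z$. The sum is empty unless $(r,s)=1$. We have $0<|\ell|\ll ZP$ and $(\ell,pp')=1$. Hence
$$ \mathcal D(p,p')\ll Z^{O(1)}Q^\eps(PQ+Q^{3/2}). $$

\emph{The terms $p=p'$.} Choose the solution with $p\mid x$, so that $x'\equiv-z_1\bar c\mod p$. By reciprocity the phase is $-z_1\bar{gcd}/p+z_1/(pgcd)$ modulo $1$. Remove the condition $(c,d)=1$ by a sum over $h\mid(c,d)$. The sum of $\e(a\bar d/p)$ over a full period of $d$ is $-1$ when $p\nmid a$. So partial summation gives
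$$ \mathcal D(p,p)\ll Z^{O(1)}\sum_{h\leq3Q}\frac Qh\Big(\frac Q{hP}+P\Big)\ll Z^{O(1)}Q^\eps\Big(\frac{Q^2}P+QP\Big). $$

Since $(\sum|\beta_p|)^2\ll P$ and $\sum|\beta_p|^2\ll1$, we conclude that
$$ \Sigma_z\ll Z^{O(1)}Q^\eps\big(P^2Q+PQ^{3/2}+Q^2/P\big). $$
As $Q^\eta\leq P\leq Q^{1/2-\eta}$, this gives~\eqref{eq:claim2}. The proof of Proposition~\ref{prop:II}, and with it that of Theorem~\ref{th:main}, is complete. \qed

\end{document}
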